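\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hW}{\widehat W}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1}. \emph{#2}.}

\title[Separation without pressure gradient]{On Separation without Pressure Gradient for the Three-Dimensional Steady Prandtl System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Prandtl system models the flow of a slightly viscous fluid near a wall. In two dimensions, a steady layer on a fixed impermeable wall separates only under an adverse pressure gradient, and the singularity has been described rigorously. In three dimensions, steady separation has been studied by numerical and formal methods. This paper treats a flat plate in a uniform stream, with a plane of symmetry. We prove that every crossflow converging toward this plane, however weak, destroys the attached layer at a finite distance. For an explicit class of data, which contains the Blasius profile with an arbitrarily small crossflow, we determine the singularity. The wall shear vanishes linearly, the thickness of the layer diverges with exponent $-2/3$, and the velocity converges to a universal explicit profile.
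\end{abstract}
\maketitle

\section{Introduction}

At large Reynolds number, the flow near a solid wall is described by Prandtl's boundary layer equations. The steady two-dimensional theory was founded by Oleinik \cite{OS}. She proved local existence for layers with positive wall shear, and global existence when the pressure gradient is zero or favourable. At zero pressure gradient, the solutions converge downstream to the self-similar Blasius flow (Serrin \cite{Ser}, Iyer \cite{Iyer}).

Under an adverse pressure gradient, the wall shear may vanish at a finite station $X$. This is called separation. Goldstein \cite{Gol} predicted the rate $(X-x)^{1/2}$, and Dalibard and Masmoudi \cite{DM} proved it for well-prepared data. Shen, Wang and Zhang \cite{SWZ} established separation for a wider class. Recently, Duong, Ghoul, Iyer and Maekawa \cite{DGIM} proved the stability of the square-root law and constructed the rates $(X-x)^{k/2}$, $k\geq2$. All these results are two-dimensional, and the pressure drives the singularity.

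Both the three-dimensional system and the structure of separation appear among the open problems of Oleinik and Samokhin \cite{OS}. In three dimensions, Shen, Wang and Yang \cite{SWY} proved that steady layers such as the Blasius flow are stable on any fixed bounded plate. The fluid mechanics literature suggests a different picture far downstream. Luchini \cite{Luc} found an algebraically growing three-dimensional mode of the Blasius flow, and layers whose crossflow is linear in the spanwise variable were computed in \cite{DSD,HDS}. For the entry flow in a curved duct, Stewartson, Cebeci and Chang \cite{SCC} observed numerically a singularity on the line where the secondary flow converges. Stewartson and Simpson \cite{SS} analysed this collision by formal expansions. To our knowledge, there is no proof that a crossflow alone causes steady separation, and no rigorous description of such a singularity.

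We consider a flat plate $y=0$ in a uniform stream, so that the pressure is constant. With $x\geq1$ the streamwise and $z$ the spanwise variable, the system reads
\begin{equation}\label{prandtl}
\begin{cases}
uu_x+vu_y+wu_z=u_{yy},\\
uw_x+vw_y+ww_z=w_{yy},\\
u_x+v_y+w_z=0,\\
(u,v,w)|_{y=0}=0,\qquad (u,w)\to(1,0)\ \text{ as }y\to\infty.
\end{cases}
\end{equation}
A solution is called a \emph{regular flow} on $[1,X)$ if it is smooth near the plane $z=0$ for $1\leq x<X$, $y\geq0$, and if on this plane
\[
w=0,\qquad u_y>0,\qquad (u-1,u_y,w_z)\to0\ \text{ as }y\to\infty,\text{ locally uniformly in }x.
\]
The first condition holds for every flow that is symmetric about $z=0$. We write $a=-w_z|_{z=0}$, so that $a>0$ means that the crossflow converges. The data are the traces $(u_0,a_0)$ of $(u,a)$ at $x=1$, $z=0$. Throughout, $u_0$ increases from $0$ to $1$ on $[0,\infty)$, with positive derivative.

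Closed equations for traces on a symmetry set were used by E and Engquist \cite{EE} to prove blowup for the unsteady Prandtl equation. Blowup profiles for such traces were obtained in \cite{CGIM} for that equation, in \cite{CIL} for the inviscid primitive equations, and in \cite{ILQT} for their coupling with a temperature. In our problem, we take $\sigma=u^3\in[0,1)$ as an independent variable on $z=0$, and set $W=u_y$ and $q=a/u$. Section \ref{sec:reduction} shows that
\begin{equation}\label{trace}
W_x=W^2\cB W-qW,\qquad q_x=W^2\cA q+q^2,\qquad W|_{\sigma=1}=q|_{\sigma=1}=0,
\end{equation}
where
\[
\cB f=9\sigma f''+6f',\qquad \cA f=9\sigma f''+12f'.
\]
For functions of $\sigma$, a prime always denotes $\pa_\sigma$. The data become $(W_0,q_0)$, and the Blasius flow becomes $W=x^{-1/2}W_B(\sigma)$, $q=0$.

\begin{definition}[Admissible data]\label{def:adm}
The data are admissible if $W_0,q_0\in C^\infty([0,1))\cap C([0,1])$ are positive on $[0,1)$ and vanish at $1$, if $q_0'<0$, and if $G_0=W_0\cB W_0$ and $F_0=W_0^2\cA q_0/q_0$ are bounded and satisfy
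\begin{equation}\label{adm}
G_0\leq-\tfrac12+q_0,\qquad F_0\geq-1-(1-\delta)q_0\qquad\text{for some }\delta\in(0,1].
\end{equation}
\end{definition}

Condition \eqref{adm} says that $\pa_x(\sqrt x\,W)\leq0$ and $\pa_x(xq)\geq\delta q^2$ at $x=1$. It requires no closeness to a singular profile. The profile that emerges is the function $\Phi$ defined by
\[
\frac{d\Phi}{dY}=1+\Phi^3,\quad \Phi(0)=0,\qquad 0\leq Y<Y_*=\int_0^\infty\frac{dt}{1+t^3}=\frac{2\pi}{3\sqrt3}.
\]

\begin{theorem}[Profile of Separation]\label{thm:profile}
For all admissible data there exist $X\in(1,\infty)$, constants $g,s>0$, and a regular flow $(u(x,y),v(x,y),-z\,a(x,y))$ on $[1,X)$ with these data, which behaves as follows. Set
\[
\tau=X-x,\qquad A=(\tau/s)^{1/3},\qquad \nu=\frac{A}{g\tau}=g^{-1}s^{-1/3}\tau^{-2/3}.
\]
As $\tau\to0$, the wall shear and the displacement thickness satisfy
\begin{equation}\label{law}
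u_y(x,0)=g\tau+O(\tau^3),\quad a_y(x,0)=g+O(\tau^2),\quad \int_0^\infty(1-u)\,dy=\nu\big(Y_*+O(\tau^{1/4})\big).
\end{equation}
Locally uniformly in $Y\in[0,Y_*)$,
\begin{equation}\label{profile}
u(x,\nu Y)=A\big(\Phi(Y)+O(\tau^{1/4})\big),\qquad
a(x,\nu Y)=\frac A\tau\Big(\frac{\Phi(Y)}{1+\Phi(Y)^3}+O(\tau^{1/4})\Big),
\end{equation}
while $u(x,\nu Y)\to1$ for $Y>Y_*$. Every regular flow with the same data has the same traces $(u,a)$, and hence cannot be continued past $X$.
\end{theorem}

\begin{remark}
By \eqref{law}, the skin friction is $(u_y,w_y)|_{y=0}=-g\,(x-X,z)+O(\tau^3+\tau^2|z|)$. Seen from upstream, the separation point is thus a star node of the skin friction field. By \eqref{profile}, the shear layer is lifted to the height $\nu Y_*$, above a region of slow fluid.
\end{remark}

The breakdown itself does not depend on admissibility. For a weak crossflow, its location is governed by
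\[
\mu_*=\inf_{0\neq\psi\in C_c^\infty(0,1)}\frac{\int_0^1\psi_\eta^2\,d\eta}{\int_0^1\eta\,\psi^2\,W_B(\eta^3)^{-2}\,d\eta}.
\]

\begin{theorem}[Separation Distance]\label{thm:distance}
There is no regular flow on $[1,\infty)$ with $a_0\geq0$ and $a_0\not\equiv0$. Moreover, let $u_0$ be the Blasius profile and $a_0=\eps\,u_0\,\pa_yu_0$. These data are admissible for every $\eps>0$, and their separation point satisfies
\[
\lim_{\eps\to0}\frac{\log X_\eps}{\log(1/\eps)}=\frac1{1-\mu_*},\qquad\text{where }\ \frac12\leq\mu_*<1.
\]
\end{theorem}

Thus Oleinik's global existence theorem does not extend to three dimensions, even for arbitrarily weak crossflow. The number $1-\mu_*$ is Luchini's growth exponent. Its numerical value, about $0.213$, is not used below.

\begin{remark}[Stability]
For the data of Theorem \ref{thm:distance}, both inequalities in \eqref{adm} are strict on $[0,1)$ when $\delta=\frac12$. Whenever they are strict, Theorem \ref{thm:profile} applies to all smooth perturbations of $(W_0,q_0)$ that are small in $C^2$ and supported in a given compact subset of $[0,1)$. It also covers large data. If $W_0$ and $f$ are smooth, positive and equal to $W_B$ near $\sigma=1$, and $f'<0$, then $(W_0,\Lambda f)$ is admissible for all large $\Lambda$.
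\end{remark}

\begin{remark}
The flows that we construct solve \eqref{prandtl} for all $z$, and their crossflow is linear in $z$. For another spanwise dependence, for instance a periodic one, the theorems describe the plane $z=0$ as long as a regular flow exists. They do not exclude an earlier breakdown. We do not claim \eqref{profile} for data that are not admissible.
\end{remark}

The profile comes from the solution $q=(\tau+s\sigma)^{-1}$, $W=g(\tau+s\sigma)$ of \eqref{trace} without diffusion. The main task is to show that every admissible solution enters this inviscid regime. The diffusion coefficient $W^2$ is itself unknown, so singularities in which viscosity stays at leading order must be excluded. We first propagate \eqref{adm}, by combining the scaling symmetry with the auxiliary function of Friedman and McLeod \cite{FM}. This gives $q(x,0)\asymp1/\tau$ and $W_x<0$. We then rescale to the viscous sublayer. There the decay of $W$ damps the viscous terms, and $q$ and $W$ become flat. Next, the gradients $W'$ and $-Wq'/q$ solve a cooperative system, for which an explicit barrier turns flatness at one station into bounds up to $X$. Finally, an $H^1$ estimate with a power weight yields the limit at the wall. Weighted $H^1$ estimates at the boundary, paired with a maximum principle farther out, were used for trace equations in \cite{CIL,ILQT}.

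Section \ref{sec:reduction} derives \eqref{trace} and the identities that we need. Section \ref{sec:breakdown} proves breakdown for general data. Section \ref{sec:existence} constructs the solution for admissible data and completes the proof of Theorem \ref{thm:distance}. Section \ref{sec:sublayer} treats the sublayer. Section \ref{sec:profile} contains the estimates up to the separation point and the proof of Theorem \ref{thm:profile}.

\section{Derivation of the Trace System}\label{sec:reduction}

\subsection{Reduction in Crocco Variables}
By a \emph{solution} of \eqref{trace} on $[1,X)$ we mean a pair that is smooth on $[1,X)\times[0,1)$ and continuous up to $\sigma=1$, with $W>0$ for $\sigma<1$.

\begin{lemma}[Reduction]\label{lem:reduction}
The traces of a regular flow form a solution of \eqref{trace}. Conversely, if $(W,q)$ is a solution and $\log(W/W_0)$ is bounded on compact intervals of $x$, then $(W,q)$ comes from a regular flow $(u(x,y),v(x,y),-z\,a(x,y))$.
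\end{lemma}

\begin{proof}
Let $L=u\pa_x+v\pa_y-\pa_y^2$. We restrict to $z=0$ the first and third equations of \eqref{prandtl} and the $z$-derivative of the second:
\begin{equation}\label{plane}
Lu=0,\qquad La=a^2,\qquad u_x+v_y=a.
\end{equation}
Differentiating $Lu=0$ gives $Lu_y=-(u_x+v_y)u_y$. In Crocco's variable $\eta=u$, we have $L=\eta\pa_x-W^2\pa_\eta^2$. Since $u_{yy}=0$ at the wall, we obtain
\begin{equation}\label{crocco}
W^2W_{\eta\eta}=\eta(W_x+qW),\qquad W^2(\eta q)_{\eta\eta}=\eta^2(q_x-q^2),\qquad W_\eta|_{\eta=0}=0.
\end{equation}
This is \eqref{trace}, because $f_{\eta\eta}=\eta\,\cB f$ and $(\eta f)_{\eta\eta}=\eta^2\cA f$.

To see smoothness in $\sigma$, let $W_{[j]}(x)$ and $q_{[j]}(x)$ be the Taylor coefficients at $\eta=0$. Suppose that $j$ is the least index, not divisible by $3$, for which they do not both vanish identically. The terms of order $\eta^{j-2}$ and $\eta^{j-1}$ in the two equations give $j(j-1)W_{[j]}=0$ and $q_{[j]}=0$. As $W_{[1]}=0$, this is a contradiction. Only powers of $\eta^3$ occur, and Taylor's formula shows that $W,q$ are smooth in $(x,\sigma)$.

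Conversely, define $u$ by $y=\int_0^ud\eta/W$, and set $a=uq$ and $v=(u_{yy}-uu_x)/u_y$. The conditions at infinity follow from $\int_0^1d\eta/W_0=\infty$ and the bound on $\log(W/W_0)$. We have $Lu=0$ and $v|_{y=0}=0$. Then \eqref{crocco} gives $La=a^2$ and $Lu_y=-au_y$, so that $u_x+v_y=a$. By \eqref{plane}, $(u,v,-za)$ solves \eqref{prandtl}.
\end{proof}

\subsection{Maximum Principle and Identities}
Our operators have the form $\cL=9\sigma D\pa_\sigma^2+b\,\pa_\sigma$, with $D\geq0$ and $b|_{\sigma=0}\geq0$. They act on domains $0\leq\sigma\leq\rho(x)$ with $\rho$ nonincreasing. Suppose that $f-\bar f$ is negative at the initial station and on $\sigma=\rho(x)$. At a point of \emph{first contact} between $f$ and $\bar f$, we have $(\pa_x-\cL)(f-\bar f)\geq0$. This includes contact at $\sigma=0$, where $(f-\bar f)'\leq0$. The usual comparison principles for linear equations and cooperative systems therefore hold with no boundary condition at the wall.

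Away from $\sigma=0,1$, system \eqref{trace} is uniformly parabolic when $W$, $1/W$ and $q$ are bounded. The Krylov--Safonov and Schauder estimates \cite{Lie} then bound all derivatives on smaller intervals of $\sigma$, in terms of these bounds and the data. We call this \emph{interior regularity}.

Since $\cB f=9\sigma^{1/3}(\sigma^{2/3}f')'$ and $\cA f=9\sigma^{-1/3}(\sigma^{4/3}f')'$, for smooth $f$ and constant $h$ we have, on any interval $[0,\rho]$,
\begin{equation}\label{elliptic}
\cB f\leq h\implies f'\leq h/6,\qquad \cA f\leq h\implies f'\leq h/12.
\end{equation}

When $q>0$, we use the notation
\[
p=\frac1q,\quad \beta=-\frac{W_x}{W},\quad n=W',\quad m=-\frac{Wq'}{q}=\frac{Wp'}{p},\quad E=1+p_x=-\frac{W^2\cA q}{q^2},\quad \varphi=\log(qW).
\]

\begin{lemma}[Identities]
We have $W\cB W=q-\beta$ and
\begin{align}
n_x&=9\sigma W^2n''+(15W^2+18\sigma Wn)n'+12Wn^2+q(m-n),\label{eq:n}\\
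m_x&=9\sigma W^2m''+(21W^2-18\sigma Wm)m'+9Wm(n-m),\label{eq:m}\\
\varphi_x&=W^2\cB\varphi+9\sigma(m^2+n^2)-6Wm,\label{eq:phi}\\
E&=W^2\cA p-18\sigma m^2p,\label{eq:p}\\
E_x&=W^2\cA E-36\sigma WmE'-2\beta E+18\sigma m^2(E-1).\label{eq:E}
\end{align}
Moreover, $V=-W_x=\beta W$ satisfies
\begin{equation}\label{eq:V}
V_x=W^2\cB V+(q-2\beta)V+Wq_x.
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{eq:n} and \eqref{eq:V} are the derivatives of the equation for $W$. Set
\[
G=W\cB W=9\sigma Wn'+6Wn,\qquad F=W^2\cA q/q=9\sigma(m^2+mn-Wm')-12Wm.
\]
Then $(\log W)_x=G-q$ and $(\log q)_x=F+q$, so $m_x=mG-WF'$ and $\varphi_x=F+G$. We obtain \eqref{eq:m} and \eqref{eq:phi} from
\[
F'=-9\sigma Wm''-21Wm'+18\sigma mm'+9\sigma mn'+9m^2-3mn,\qquad \varphi'=(n-m)/W.
\]
Equation \eqref{eq:p} is the equation for $q$ written for $p$. Its last term is $18\sigma W^2p'^2/p$, and differentiating in $x$ gives \eqref{eq:E}.
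\end{proof}

\section{Breakdown for a General Converging Crossflow}\label{sec:breakdown}

\subsection{The Blasius Eigenvalue}
Since the Blasius flow solves \eqref{trace}, we have $W_B\cB W_B=-\frac12$, and hence $W_B'<0$. Let $\psi_\mu$ solve
\begin{equation}\label{sturm}
\psi_{\eta\eta}+\mu\,\eta\,W_B(\eta^3)^{-2}\psi=0
\end{equation}
with $\psi(0)=0$ and $\psi_\eta(0)=1$. By the Taylor argument of Lemma \ref{lem:reduction}, $\psi_\mu=\eta\,\phi_\mu(\eta^3)$ with $\phi_\mu$ smooth. It satisfies $\phi_\mu(0)=1$ and $W_B^2\cA\phi_\mu=-\mu\phi_\mu$. The first Dirichlet eigenvalue of \eqref{sturm} on $(0,t)$ decreases strictly to $\mu_*$ as $t\uparrow1$. Thus $\phi_\mu$ has a zero in $(0,1)$ if and only if $\mu>\mu_*$.

\begin{lemma}\label{lem:blasius}
We have $-1\leq W_B\cA W_B\leq-\frac12$, $\frac12\leq\mu_*<1$, and $W_B\leq C\phi_{\mu_*}\leq C$.
\end{lemma}

\begin{proof}
On $[0,\sigma)$ we have $\cB W_B>-1/(2W_B(\sigma))$. Integrating as in \eqref{elliptic} gives $W_BW_B'>-\frac1{12}$ for $\sigma>0$. Hence $W_B\cA W_B=-\frac12+6W_BW_B'\in(-1,-\frac12)$ on $(0,1)$. The function $\psi=\eta W_B(\eta^3)$ is therefore concave. It vanishes at $0$ and $1$, and
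\[
\int_0^1\psi_\eta^2\,d\eta\leq-\int_0^1\eta^3W_B\cA W_B\,d\eta<\int_0^1\eta^3\,d\eta=\int_0^1\eta\,\psi^2W_B^{-2}\,d\eta.
\]
Approximating $\psi$ in $H_0^1$ and using Fatou's lemma, we get $\mu_*<1$.

For $\mu=\frac12$, the function $W_B(\eta^3)$ is a positive solution of \eqref{sturm}. Sturm's separation theorem gives $\mu_*\geq\frac12$. Consequently the Wronskian $W_B^2\,\pa_\eta(\psi_{\mu_*}/W_B)$ is nonincreasing. If it were negative somewhere, $\psi_{\mu_*}$ would vanish in $(0,1)$, because $\int_0^1W_B^{-2}d\eta=\infty$. So $\psi_{\mu_*}/W_B$ is nondecreasing, and $W_B\leq C\phi_{\mu_*}$. Finally, $\phi_{\mu_*}\leq1$ by \eqref{elliptic}.
\end{proof}

\subsection{Construction of Subsolutions}

\begin{proposition}[Breakdown]\label{prop:breakdown}
Let $(W,q)$ be a solution on $[1,X)$ with $2<X\leq\infty$, $q_0\geq0$ and $q_0\not\equiv0$. Let $\mu\in(\mu_*,1)$, and let $\sigma_\mu$ be the first zero of $\phi_\mu$. Then
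\[
q_{\min}:=\min_{[0,\sigma_\mu]}q(2,\cdot)>0\qquad\text{and}\qquad X\leq C_\mu\big(1+q_{\min}^{-1/(1-\mu)}\big).
\]
\end{proposition}

\begin{proof}
\step{1}{Positivity} The maximum principle gives $q\geq0$, and the strong maximum principle gives $q>0$ for $x>1$, $0<\sigma<1$. Choose $0<c\leq12\min W^2$, the minimum being over $[\frac32,2]\times[0,\frac12]$, and choose $0<\sigma_0<\frac12\min(c,1)$. For small $\eps>0$, the subsolution $\eps(\sigma-\sigma_0+c(x-\frac32))$ lies below $q$ on $[\frac32,2]\times[0,\sigma_0]$. Hence $q(2,0)>0$ as well.

\step{2}{A universal bound for $W$} Let $\overline W=(x-1+\eps')^{-1/2}W_B+\eps$. Given $\eps>0$, we have $\overline W>W_0$ at $x=1$ for small $\eps'>0$. Since $\cB\overline W<0$, a first contact would give
\[
\overline W_x\leq W_x\leq\overline W^2\cB\overline W<(\overline W-\eps)^2\cB\overline W=\overline W_x.
\]
Thus $W^2\leq W_B^2/(x-1)$.

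\step{3}{The linear stage} On $[0,\sigma_\mu]$ we have $\cA\phi_\mu\leq0$. By Step 2, $q_{\min}(x-1)^{-\mu}\phi_\mu$ is a subsolution of $\pa_x-W^2\cA$ there. With $\sigma_1=\sigma_\mu/2$, it follows that $q\geq c_\mu q_{\min}x^{-\mu}$ on $[2,X)\times[0,\sigma_1]$.

\step{4}{The nonlinear stage} Let $\zeta=(1-\sigma/\sigma_1)^2$. Since $\cA\zeta>0$ near $\sigma_1$, we have $\cA\zeta\geq-C\zeta^2$ on $[0,\sigma_1]$. For $x_1\in[2,X)$ put
\[
h=c_\mu q_{\min}x_1^{-\mu},\qquad \underline q=\frac{h\zeta}{1-\frac12(x-x_1)h\zeta}.
\]
Then $\underline q_x=\frac12\underline q^2$. As $\underline q$ is a convex increasing function of $\zeta$, we have $\cA\underline q\geq-C\underline q^2/h$. By Step 2, $W^2\cA\underline q\geq-C'\underline q^2/(x_1h)$ for $x\geq x_1$, where $C'\geq1$ depends only on $\mu$. If $x_1h\geq2C'$, then $\underline q$ is a subsolution, and $q\geq\underline q$ on $[0,\sigma_1]$. Since $\underline q$ becomes infinite at $x_1+2/h\leq2x_1$, we get $X\leq2x_1$. Now take the least $x_1\geq2$ with $c_\mu q_{\min}x_1^{1-\mu}\geq2C'$. If this $x_1$ is not below $X$, the bound on $X$ is immediate.
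\end{proof}

Together with Lemma \ref{lem:reduction}, this proves the first assertion of Theorem \ref{thm:distance}.

\section{The Solution for Admissible Data}\label{sec:existence}

\subsection{Existence, Uniqueness and Monotonicity}

\begin{proposition}\label{prop:existence}
For admissible data there is a solution of \eqref{trace} on an interval $[1,X)$ with $X<\infty$. It satisfies, for $\sigma<1$,
\begin{equation}\label{mono}
q>0,\qquad q'\leq0,\qquad J:=xq_x+q-\delta q^2\geq0,\qquad K:=-xW_x-\tfrac12W\geq0,
\end{equation}
and
\begin{equation}\label{typeI}
\frac1{X-x}\leq q(x,0)\leq\frac{C}{X-x}.
\end{equation}
The functions $\alpha=q_x/q$ and $\beta$ are bounded on $[1,X']\times[0,1)$ for each $X'<X$. Any other solution with the same data coincides with this one.
\end{proposition}

\begin{proof}
Suppose that, at a station $x_1\geq1$, \eqref{mono} holds and $\alpha,\beta$ are bounded, the $x$-derivatives being computed from \eqref{trace}. At $x_1=1$ this follows from Definition \ref{def:adm}. Steps 1--4 construct a solution with the same properties on $I=[x_1,x_1+1/(2q(x_1,0))]$.

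\step{1}{A truncated problem} Fix $\rho\in(\frac34,1)$ and a smooth nonincreasing $\chi(\sigma)$, equal to $1$ on $[0,2\rho-1]$ and to $0$ near $\rho$. With $D=\chi W^2$, consider on $[0,\rho]$
\begin{equation}\label{trunc}
W_x=D\cB W-qW-\frac{1-\chi}{2x}W,\qquad q_x=D\cA q+q^2.
\end{equation}
Each unknown $f$ satisfies $f_x=Pf''+Qf'+(\text{terms of order zero})$, where $P=9\sigma D$, and $Q=6D$ or $12D$. Let $k\geq5$, and equip $H^k$ with the product $\int(fh+f^{(k)}h^{(k)})$. In the $H^k$ energy estimate, the terms with more than $k$ derivatives are
\begin{align*}
\int f^{(k)}\big(Pf^{(k+2)}+(kP'+Q)f^{(k+1)}\big)={}&-\int P|f^{(k+1)}|^2-\tfrac12\big((k-1)P'+Q\big)|f^{(k)}|^2\Big|_{\sigma=0}\\
&-\tfrac12\int\big((k-1)P''+Q'\big)|f^{(k)}|^2.
\end{align*}
The first two terms on the right are nonpositive. By the standard product estimates, the $H^k$ product of the right side of \eqref{trunc} with $(W,q)$ is at most $C_k(\|(W,q)\|_{C^2})(1+\|(W,q)\|_{H^k}^2)$. This holds for all smooth pairs, without boundary conditions. As in Temam \cite{Tem}, we apply Galerkin's method with a basis that is orthogonal in both $L^2$ and $H^k$. Its elements solve ODEs with constant coefficients, so they are smooth. We obtain a local $H^k$ solution, which is unique by the maximum principle. It is therefore smooth, and it continues as long as its $C^2$ norm is bounded.

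\step{2}{Signs} The equation for $W$ shows that $W>0$. The maximum principle for $q$ and $q'$ gives $q>0$ and $q'\leq0$. Thus $q_x\leq q^2$ at the wall, and $q\leq2q(x_1,0)$ for $x\in I$. Differentiating \eqref{trunc} in $x$, we find
\begin{align*}
J_x-D\cA J&=\Big(2q-\frac{2K}{xW}\Big)J+\frac{2(q+(x-\delta)q^2)}{xW}K+18\delta\sigma Dq'^2,\\
K_x-D\cB K&=\Big(2\chi W\cB W-q-\frac{1-\chi}{2x}\Big)K+WJ+\delta Wq^2.
\end{align*}
Let $J_1,K_1\geq0$ be the values at $x_1$ for \eqref{trace}. For \eqref{trunc}, the initial values are $\chi J_1+(1-\chi)(q+(x_1-\delta)q^2)$ and $\chi K_1+(1-\chi)x_1qW$. The system is cooperative, so $J,K\geq0$. In particular $\alpha\geq-1$ and $\beta>0$. Next,
\begin{align*}
\alpha_x&=D\big(\cA\alpha+18\sigma q^{-1}q'\alpha'\big)-2\beta(\alpha-q)+q\alpha,\\
\beta_x&=D\big(\cB\beta+18\sigma W^{-1}W'\beta'\big)+2\beta\Big(q+\frac{1-\chi}{2x}-\beta\Big)+q\alpha-\frac{1-\chi}{2x^2}.
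\end{align*}
The maximum principle bounds first $\alpha$ and then $\beta$ from above, independently of $\chi$. Hence $W$ and $q$ stay comparable to their values at $x_1$, and $D\cB W$ and $D\cA q$ are bounded.

\step{3}{Derivatives} Differentiate \eqref{trunc} $k\geq1$ times in $\sigma$. When all derivatives fall on one factor $W$ of $D$, we obtain $2W^{(k)}/W$ multiplied by $D\cB W$ or $D\cA q$, which are bounded. So, for $f=W,q$,
\begin{equation}\label{kth}
\big|\big(\pa_x-9\sigma D\pa_\sigma^2-b_{k,f}\pa_\sigma\big)f^{(k)}\big|\leq C\big(1+|W^{(k)}|+|q^{(k)}|\big).
\end{equation}
Here $b_{k,f}$ is positive at $0$ and vanishes near $\rho$. The constant depends on $\chi$, on $\min W$, on the bounds of Step 2 and on the derivatives of order below $k$. By induction and the maximum principle, all derivatives are bounded. The truncated solution therefore exists on $I$.

\step{4}{Removing the truncation} Let $\rho\to1$. Step 2 and interior regularity give uniform bounds for all derivatives on compact subsets of $(0,1)$. On $[0,\frac12]$, where $\chi=1$, we apply \eqref{kth} with the bounded boundary values at $\sigma=\frac12$. A subsequence converges to a solution on $I$ with the required properties. It vanishes continuously at $\sigma=1$, being comparable to its data.

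We iterate, obtaining stations $x_j\uparrow X$. Proposition \ref{prop:breakdown} gives $X<\infty$, so $q(x_j,0)\to\infty$. As $p_x\geq-1$ at the wall, the lower bound in \eqref{typeI} follows. The upper bound follows by integrating $(xq)_x\geq\delta X^{-2}(xq)^2$.

\step{5}{Uniqueness} Let $(\widetilde W,\tilde q)$ be another solution, and work on a common compact interval of $x$. The function $W\cB W=q-\beta$ is bounded. It is negative near $\sigma=1$, since $\beta\geq1/(2x)$. Hence $\cB W$ is bounded above. Put $d(x)=\sup|\tilde q-q|$, and let $h_x=Ch+d$ with $h(1)=0$. We claim that $e^{-h}W\leq\widetilde W\leq e^hW$ as long as $h\leq1$, if $C$ is large.

Let $\theta=\eps e^{\Lambda x}$. At a first contact of $\widetilde W$ with $e^hW+\theta$,
\[
\widetilde W_x\leq\widetilde W^2e^h\cB W-\tilde q\widetilde W\leq e^hW\big(e^{2h}W\cB W-q+d\big)+C'\theta\leq(e^hW)_x+C'\theta.
\]
At a first contact with $e^{-h}W-\theta$, we have $-C\theta\leq\widetilde W^2-e^{-2h}W^2\leq0$, and in the same way $\widetilde W_x\geq(e^{-h}W)_x-C'\theta$. Both are impossible if $\Lambda>C'$ and $\eps$ is small. Letting $\eps\to0$ proves the claim. Finally,
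\[
\big(\pa_x-\widetilde W^2\cA-\tilde q-q\big)(\tilde q-q)=\big(\widetilde W^2/W^2-1\big)(q_x-q^2)=O(h).
\]
So $d(x)\leq C\int_1^xh$, and Gronwall's lemma gives $h=d=0$.
\end{proof}

\subsection{The Separation Distance for the Blasius Flow}

\begin{proof}[End of the proof of Theorem \ref{thm:distance}]
The data are $W_0=W_B$ and $q_0=\eps W_B$. Thus $G_0=-\frac12$ and $F_0=W_B\cA W_B$, and they are admissible by Lemma \ref{lem:blasius}. If $X_\eps>2$, then \eqref{mono} gives $q(2,\cdot)\geq\eps W_B/2$. By Proposition \ref{prop:breakdown}, $X_\eps\leq C_\mu\eps^{-1/(1-\mu)}$ for $\eps\leq1$ and every $\mu\in(\mu_*,1)$.

For the lower bound, fix $\omega\in(0,\frac12)$ and consider an initial interval on which $xq\leq\omega$. There $\underline W=\sqrt{(1-2\omega)/x}\,W_B$ satisfies $\underline W_x\leq\underline W^2\cB\underline W-q\underline W$. At a first contact of $W$ with $\underline W-\eps'$, where $\eps'>0$, we would have
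\[
W_x\geq W^2\cB\underline W-qW>\underline W^2\cB\underline W-q\underline W\geq\underline W_x.
\]
Hence $W\geq\underline W$. With $\mu'=(1-2\omega)\mu_*-\omega$, the function $x^{-\mu'}\phi_{\mu_*}$ is then a supersolution of $\pa_x-W^2\cA-q$. Lemma \ref{lem:blasius} gives $xq\leq C\eps x^{1-\mu'}$. By continuity, $xq\leq\omega$ as long as $C\eps x^{1-\mu'}<\omega$. In view of \eqref{typeI}, $X_\eps\geq(\omega/(C\eps))^{1/(1-\mu')}$. We conclude by letting $\mu\downarrow\mu_*$ and $\omega\downarrow0$.
\end{proof}

\section{Rescaling near the Wall---The Viscous Sublayer}\label{sec:sublayer}

\subsection{Definitions and A-priori Estimates}
From now on, $(W,q)$ is the solution of Proposition \ref{prop:existence}, and the constants $c,C>0$ may depend on it. By \eqref{mono} and \eqref{typeI}, with $\tau=X-x$,
\begin{equation}\label{basic}
\beta>0,\qquad m\geq0,\qquad q\leq C/\tau,\qquad q_x\geq cq^2-q.
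\end{equation}
We introduce the wall shear, the width of the sublayer and the rescaled quantities
\[
\lambda(x)=W(x,0),\qquad \ell=\lambda^2\tau,\qquad \xi=\sigma/\ell,\qquad \hW=W/\lambda.
\]
Then $\tau W^2\cA=\hW^2\cA_\xi$, where $\cA_\xi=9\xi\pa_\xi^2+12\pa_\xi$, and similarly for $\cB$.

\begin{lemma}[Size of the shear]\label{lem:size}
We have $n\geq-C$ for $\sigma\leq\frac12$, and
\begin{equation}\label{scales}
0<-\tau\lambda_x/\lambda\leq C,\qquad 1\leq-\tau\ell_x/\ell\leq C_1.
\end{equation}
If $x_1$ is close to $X$, then on $\Omega=[x_1,X)\times[0,\ell(x_1)]$,
\begin{equation}\label{tight}
\hW\geq1-C\tau\xi,\qquad \hW^2\leq C(1+\xi)^{1-1/C_1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=\frac34-\sigma$, and take $M\geq2\sup W$ so large that $n>-M/d$ at $x=1$. At a first contact of $n$ with $-M/d$, equation \eqref{eq:n} gives
\[
0\geq n_x\geq18\sigma WM(M-W)d^{-3}+WM(12M-15W)d^{-2}>0.
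\]
So $n>-M/d$. Since $-\lambda_x/\lambda=(q-6Wn)|_{\sigma=0}$, we obtain \eqref{scales}. We also obtain $W\geq\lambda-C\sigma$ for $\sigma\leq\frac12$, which gives the first bound in \eqref{tight}.

For $\xi\leq1$ and small $\tau$ we now have $W\geq\lambda/2$, so $\cB W\leq q/W\leq C\lambda/\ell$. By \eqref{elliptic}, $\hW\leq C$ there. If $(x,\sigma)\in\Omega$ and $\xi\geq1$, choose $\bar x\in[x_1,x]$ with $\ell(\bar x)=\sigma$, and put $\bar\tau=X-\bar x$. Since $W$ decreases in $x$,
\[
W(x,\sigma)^2\leq W(\bar x,\sigma)^2\leq C\lambda(\bar x)^2=C\sigma/\bar\tau.
\]
Thus $\hW^2\leq C\xi\tau/\bar\tau$. By \eqref{scales}, $\xi=\ell(\bar x)/\ell(x)\leq(\bar\tau/\tau)^{C_1}$, and the second bound follows.
\end{proof}

The coefficient $\beta$ acts as a damping in \eqref{eq:E}. Near the wall it has the full strength $1/\tau$.

\begin{lemma}[Damping]\label{lem:damping}
There is $\xi_1\in(0,\frac13)$ such that, if $x_1$ is close to $X$, then $\beta\geq c/\tau$ for $x\geq x_1$ and $\xi\leq2\xi_1$.
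\end{lemma}

\begin{proof}
By \eqref{basic}, $-W^2\cA q=q^2-q_x\leq C/\tau^2$. For $\xi\leq1$, \eqref{elliptic} and \eqref{typeI} give $\tau q\geq1-C\xi$. Choose $\xi_1$ such that $\tau q\geq\frac12$ for $\xi\leq3\xi_1$. In this region, $Wq_x\geq c\lambda/\tau^2$ when $\tau$ is small.

Let $\underline V=k\lambda\tau^{-1}(3\xi_1-\xi)$. It vanishes at $\xi=3\xi_1$, and it lies below $V>0$ at $x_1$ if $k$ is small. By Lemma \ref{lem:size}, $|(\pa_x-W^2\cB)\underline V|\leq Ck\lambda/\tau^2$. At a first contact, \eqref{eq:V} gives
\[
(\pa_x-W^2\cB)V\geq Wq_x-2\underline V^2/W\geq(c-Ck^2)\lambda/\tau^2.
\]
This is impossible for small $k$. Hence $V\geq\underline V$, and the lemma follows from $\hW\leq C$.
\end{proof}

\subsection{Flatness of the Crossflow}

\begin{lemma}\label{lem:flatq}
Let $R>0$. As $\tau\to0$, uniformly for $\xi\leq R$,
\begin{equation}\label{flatq}
\tau q=1+o(1),\qquad \tau^2q_x\geq1-o(1),\qquad m=o(\lambda/\ell).
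\end{equation}
\end{lemma}

\begin{proof}
\step{1}{A differential inequality} Let $H=E-p=1-(q_x+q)/q^2$. By \eqref{basic}, $H\leq1$. Put $\cL=W^2\cA-36\sigma Wm\pa_\sigma$. Equation \eqref{eq:p} gives $(\pa_x-\cL)p=-1+18\sigma m^2p$. Subtracting this from \eqref{eq:E},
\[
(\pa_x-\cL+2\beta)H=1-2\beta p+18\sigma m^2(H-1)\leq1.
\]

\step{2}{A supersolution} For small $k,\kappa\in(0,1)$, let
\[
\overline H=\tau^\kappa\Theta(\xi),\qquad \Theta=1+k\frac{\xi}{\xi+\xi_1}+k^2\xi.
\]
Since $\Theta_\xi\geq0$, $m\geq0$ and $\pa_x\xi\geq\xi/\tau$,
\[
\tau^{1-\kappa}(\pa_x-\cL+2\beta)\overline H\geq S-\kappa\Theta,\qquad S:=\xi\Theta_\xi-\hW^2\cA_\xi\Theta+2\tau\beta\Theta.
\]
For $\xi\leq2\xi_1$, Lemma \ref{lem:damping} gives $S\geq2c-Ck$. For $\xi\geq2\xi_1$, we use
\[
\cA_\xi\frac{\xi}{\xi+\xi_1}=\frac{6\xi_1(2\xi_1-\xi)}{(\xi+\xi_1)^3}\leq0
\]
and the bound $12\hW^2\leq\xi/2+C$, which follows from \eqref{tight}. They give
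\[
S\geq k\frac{\xi_1\xi}{(\xi+\xi_1)^2}+k^2\Big(\frac\xi2-C\Big).
\]
For small $k$, the right side is positive on $[2\xi_1,\infty)$ and grows linearly. We can therefore fix $k$, and then $\kappa$, so that $S\geq2\kappa\Theta$ on $\Omega$. Thus $(\pa_x-\cL+2\beta)\overline H\geq\kappa\tau^{\kappa-1}\geq c$. Also $\overline H\geq c$ at $x=x_1$, and on $\sigma=\ell(x_1)$, where $\xi\geq c/\tau$. By comparison, $H\leq C\overline H$, that is,
\begin{equation}\label{Ebound}
E\leq p+C\tau^\kappa(1+\xi)\qquad\text{on }\Omega.
\end{equation}

\step{3}{Conclusion} At the wall, $p\leq\tau$ and $0\leq E\leq C\tau^\kappa$. So $p(x,0)=\int_x^X(1-E)=\tau(1+O(\tau^\kappa))$. For $\xi\leq R$ and small $\tau$, we have $\frac12\leq\hW\leq C_R$ and $-W^2\cA q=q^2E\leq C_R\tau^{\kappa-2}$. By \eqref{elliptic}, $0\leq-q'\leq C_R\tau^{\kappa-1}/\ell$. This gives the first and third claims. The second follows from $q_x=q^2(1-E)$ and \eqref{Ebound}.
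\end{proof}

\subsection{Flatness of the Shear}

\begin{lemma}\label{lem:flatW}
Let $R>0$. As $\tau\to0$, uniformly for $\xi\leq R$, we have $n\leq o(\lambda/\ell)$ and $\hW\to1$.
\end{lemma}

\begin{proof}
Let $U=W/\tau-V=W(1/\tau-\beta)$ and $\cP=\pa_x-W^2\cB+1/\tau$. Note that $U<W/\tau$. By \eqref{trace} and \eqref{eq:V},
\[
(\pa_x-W^2\cB)U=W\big(2\beta^2-q\beta-q_x-q/\tau+\tau^{-2}\big).
\]
We work in a region $\xi\leq R'$. Where $U>0$, we have $0<\beta<1/\tau$. By \eqref{flatq}, the right side is then at most $-(2\beta+1/\tau)U+o(W/\tau^2)$. Hence
\begin{equation}\label{PU}
\cP U\leq o(W/\tau^2)\qquad\text{where }U>0.
\end{equation}
Moreover, $\cP W=(1/\tau-q)W=o(W/\tau)$, and $\cP(W/\tau)=(1+o(1))W/\tau^2$. Let $Z=\sigma/(\lambda\tau^2)=\lambda\xi/\tau$. Since $\lambda$ decreases, \eqref{tight} gives
\[
\cP Z\geq\lambda\tau^{-2}(3\xi-6\hW^2)\geq-C_2\lambda/\tau^2,
\]
with $C_2>0$ independent of $R'$.

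Given $\eps>0$, use \eqref{tight} to choose $R'\geq R$ such that $\eps Z/(8C_2)\geq W/\tau$ at $\xi=R'$. For small $\bar\tau$, set
\[
\overline U=\Big(\frac\eps\tau+\frac1{\bar\tau}\Big)W+\frac{\eps Z}{8C_2}\qquad\text{on }\{\tau\leq\bar\tau,\ \xi\leq R'\}.
\]
We have $U<\overline U$ at $\tau=\bar\tau$ and at $\xi=R'$. Since $\lambda\leq2W$, we also have $\cP\overline U\geq(\frac34\eps-o(1))W/\tau^2$. By \eqref{PU}, there is no first contact. So for $\xi\leq R$ and $\tau\leq\min(\eps,1)\bar\tau$,
\[
\tau U/W\leq2\eps+\eps R/(4C_2).
\]
As $\eps$ is arbitrary, $W\cB W=(q-1/\tau)+U/W\leq o(1/\tau)$ for $\xi\leq R$. Thus $\cB W\leq o(\lambda/\ell)$, and we conclude by \eqref{elliptic} and \eqref{tight}.
\end{proof}

\section{The Profile at the Separation Point}\label{sec:profile}

\subsection{Gradient Bounds}
Flatness at a single station controls the solution up to $X$ on a fixed interval of $\sigma$.

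\begin{lemma}\label{lem:gradient}
There is $\rho_*\in(0,\frac18)$ such that $|m|+|n|\leq C$ on $[1,X)\times[0,4\rho_*]$.
\end{lemma}

\begin{proof}
\step{1}{Normalization} Apply Lemmas \ref{lem:flatq} and \ref{lem:flatW} with $R=2000$. For $x_2$ close to $X$, put $\Lambda=2\lambda(x_2)$ and $\rho=R\ell(x_2)<1$. Then $W\leq\Lambda$ and $m,n\leq\Lambda/\rho$ on $\{x_2\}\times[0,\rho]$. System \eqref{trace} is invariant under
\[
(x,\sigma,W,q)\mapsto\big(\Lambda^2(x-x_2)/\rho,\ \sigma/\rho,\ W/\Lambda,\ \rho q/\Lambda^2\big).
\]
In the new variables, $0\leq x<4/R=1/500$ and $0\leq\sigma\leq1$. We have $m,n\leq1$ at $x=0$, and $W\leq1$ throughout, since $W$ decreases in $x$. Put
\[
d=1-\sigma,\qquad k=2e^{300x}\in[2,4],\qquad h=k/d,\qquad f=2-W\in[1,2].
\]
We claim that $m<h$ and $n<fh$. This holds at $x=0$ and near $\sigma=1$. Consider a first point at which one of the inequalities fails. We shall use that, for $0\leq\sigma<1$,
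\begin{equation}\label{numeric}
\frac{111}{d}-\frac{18\sigma}{d^2}=\frac{129}d-\frac{18}{d^2}\leq\frac{129^2}{72}<300.
\end{equation}

\step{2}{The case $m=h$} Here $n-m\leq h$. Equation \eqref{eq:m}, divided by $h$, gives
\[
300\leq\frac{18\sigma W^2}{d^2}+\frac{21W^2-18\sigma Wh}{d}+9Wh\leq W\Big(\frac{21+9k}{d}-\frac{18\sigma(k-1)}{d^2}\Big).
\]
This contradicts \eqref{numeric}.

\step{3}{The case $n=fh$} Let $\cL=9\sigma W^2\pa_\sigma^2+(15W^2+18\sigma Wn)\pa_\sigma$. Here $m\leq n$, so \eqref{eq:n} gives $(\pa_x-\cL)n\leq12Wn^2$. By \eqref{trace},
\[
(\pa_x-\cL)f=qW+9W^2n+18\sigma Wn^2\geq18\sigma Wn^2.
\]
The cross term $-18\sigma W^2f'h'$ in $(\pa_x-\cL)(fh)$ is nonnegative, since $f'=-n$. Dividing the contact inequality by $n=fh$, we obtain
\[
12Wn\geq300-\frac{18\sigma W^2}{d^2}-\frac{15W^2+18\sigma Wn}{d}+18\sigma Whn.
\]
Therefore
\[
300\leq W\Big(\frac{15+12fk}{d}-\frac{18\sigma\,(fk(k-1)-1)}{d^2}\Big),
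\]
which again contradicts \eqref{numeric}. The claim is proved. Since $m\geq0$ and $n\geq-C$, and the solution is smooth for $x\leq x_2$, the lemma holds with $\rho_*=\rho/8$.
\end{proof}

We write $r=\tau+\sigma$. The symbol $\asymp$ means that the ratio is bounded above and below by positive constants.

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
On $[1,X)\times[0,2\rho_*]$ we have $|\varphi|\leq C$, $m\asymp p'\asymp1$ and $p\asymp W\asymp r$.
\end{lemma}

\begin{proof}
Let $d=4\rho_*-\sigma$. We read \eqref{eq:m} as a linear equation for $m$, whose coefficient of order zero is bounded. Since $m\geq0$,
\[
\big(9\sigma W^2\pa_\sigma^2+(21W^2-18\sigma Wm)\pa_\sigma\big)d^2\geq W^2(18\sigma-42d)\geq-Cd^2.
\]
The last inequality holds because $18\sigma-42d>0$ for small $d$. As $q_0'<0$, comparison gives $m\geq ce^{-Cx}d^2$.

Next we compare $\pm\varphi$ with $M/d+\gamma x$, where $M\geq1$ is so large that $|\varphi|<M/d$ at $x=1$. At a first contact with $\sigma>0$, we have $M/d^2=|\varphi'|\leq C/W$. So $W\leq Cd^2$, and $W^2\cB(M/d)\leq CM$. This last bound also holds at $\sigma=0$. The source in \eqref{eq:phi} is bounded, so there is no contact if $\gamma$ is large.

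On $[0,2\rho_*]$ we thus have $|\varphi|\leq C$ and $p'=me^{-\varphi}\asymp1$. By \eqref{typeI}, $p\asymp r$, and $W=pe^\varphi\asymp r$.
\end{proof}

\subsection{Interior Estimate}

\begin{lemma}[Weighted energy]\label{lem:energy}
For $f=m$ and $f=\varphi$, the energy $\mathcal I(x)=\int_0^{\rho_*}\sigma^{1/2}f'^2\,d\sigma$ is bounded on $[1,X)$. Consequently, $|f(x,\sigma)-f(x,0)|\leq C\sigma^{1/4}$ for $\sigma\leq\rho_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:m}, \eqref{eq:phi} and $\sigma\leq CW$,
\[
f_x=W^2(9\sigma f''+bf')+\mathcal R,\qquad b\in\{21,6\},\qquad |\mathcal R|\leq CW(1+\sigma|f'|).
\]
Let $T=\sigma^{1/2}f'$, so that $9\sigma f''+bf'=9\sigma^{1/2}T'+(b-\frac92)\sigma^{-1/2}T$. By Lemma \ref{lem:nondeg} and interior regularity, all boundary terms at $\sigma=\rho_*$ below are bounded. Those at $\sigma=0$ vanish. Integrating by parts twice,
\[
\tfrac12\mathcal I_x\leq C-\int T'f_x\leq C-9\int W^2\sigma^{1/2}T'^2+\frac{2b-9}{4}\int(W^2\sigma^{-1/2})'\,T^2+\int|T'\mathcal R|.
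\]
We have $2b-9>0$ and $(W^2\sigma^{-1/2})'\leq2Wn\sigma^{-1/2}\leq C\sigma^{-1/2}$. Also,
\[
\int|T'\mathcal R|\leq9\int W^2\sigma^{1/2}T'^2+C\int\sigma^{-1/2}(1+\sigma^2f'^2).
\]
Thus $\mathcal I_x\leq C(1+\mathcal I)$. We conclude by Gronwall's lemma and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}[Expansion]\label{prop:expansion}
There are $g,s>0$ such that
\begin{equation}\label{wall}
(qW)(x,0)=g+O(\tau^2),\qquad W(x,0)=g\tau+O(\tau^3),
\end{equation}
and, on $[1,X)\times[0,\rho_*]$,
\begin{equation}\label{expansion}
q=\frac{1+O(r^{1/4})}{\tau+s\sigma},\qquad \frac1W=\frac{1+O(r^{1/4})}{g(\tau+s\sigma)}.
\end{equation}
\end{proposition}

\begin{proof}
At the wall, \eqref{eq:phi} and \eqref{eq:p} read $\varphi_x=6Wn-12Wm=O(\tau)$ and $p_x+1=12W^2p'=O(\tau^2)$. Hence $\varphi(x,0)=\log g+O(\tau^2)$ for some $g>0$, and $p(x,0)=\tau+O(\tau^3)$. This proves \eqref{wall}.

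Since $p'=me^{-\varphi}$, Lemma \ref{lem:energy} gives $p'(x,\sigma)=p'(x,0)+O(\sigma^{1/4})$. For $h\leq\rho_*$, it follows that
\[
M_h(x):=\int_0^h\big(p(x,\sigma)-p(x,0)\big)\,d\sigma=\frac{h^2}2\big(p'(x,0)+O(h^{1/4})\big).
\]
Integrating \eqref{eq:p} by parts,
\[
\int_0^hE\,d\sigma=9h\,(W^2p')|_{\sigma=h}+\int_0^h\big((3W^2-18\sigma Wn)p'-18\sigma m^2p\big)\,d\sigma=O\big(h(\tau+h)^2\big).
\]
So $\pa_xM_h=O(h(\tau+h)^2)$. Fix $x$ near $X$ and take $h=X-x$. For $\bar x\in[x,X)$, we get $|M_h(\bar x)-M_h(x)|\leq Ch^4$, and therefore $|p'(\bar x,0)-p'(x,0)|\leq Ch^{1/4}$. Thus $p'(x,0)$ has a limit $s$, which is positive by Lemma \ref{lem:nondeg}. We have shown that $p'=s+O(r^{1/4})$ and $qW=g+O(r^{1/4})$. Integrating the first relation in $\sigma$ and using $p\asymp W\asymp r$ gives \eqref{expansion}.
\end{proof}

\subsection{Exterior Estimate}

\begin{lemma}\label{lem:exterior}
On $[1,X)\times[\rho_*,1)$ we have $W\geq c(1-\sigma)$.
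\end{lemma}

\begin{proof}
By Lemma \ref{lem:nondeg} and $q'\leq0$, we have $q\leq C$ in this region and $W\geq c$ at $\sigma=\rho_*$. Since $W\leq W_0$ and $G_0$ is bounded, $W^2\cB W_0\geq-CW_0$. For large $\gamma$, the function $e^{-\gamma x}W_0$ is thus a subsolution of $\pa_x-W^2\cB+q$. Hence $W\geq cW_0$. By \eqref{adm}, $W_0$ is a concave function of $\eta$ near $\eta=1$, so $W_0\geq c(1-\sigma)$.
\end{proof}

\subsection{Return to the Physical Variables}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
The existence of the flow and the uniqueness of its traces follow from Proposition \ref{prop:existence} and Lemma \ref{lem:reduction}. At the wall, $u_y=W$ and $a_y=qW$. So \eqref{wall} gives the first two relations in \eqref{law}.

For $u^3\leq\rho_*$, we insert \eqref{expansion} in $y=\int_0^ud\eta/W$ and substitute $\eta=At$. Then $r\asymp\tau+s\eta^3=\tau(1+t^3)$. Since $(1+t^3)^{-3/4}$ is integrable on $(0,\infty)$,
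\begin{equation}\label{height}
\frac y\nu=\int_0^{u/A}\frac{dt}{1+t^3}+O(\tau^{1/4})\qquad\text{uniformly for }u^3\leq\rho_*.
\end{equation}
The integral equals $\Phi^{-1}(u/A)$. Inverting \eqref{height} gives the first relation in \eqref{profile}. The second follows from $a=uq$ and \eqref{expansion}.

By \eqref{height} and Lemma \ref{lem:exterior}, every fixed level $u\in(0,1)$ lies at a height $\nu(Y_*+O(\tau^{1/4}))$. Hence $u(x,\nu Y)\to1$ for $Y>Y_*$. Finally, the displacement thickness equals $\int_0^1(1-\eta)W^{-1}d\eta$. The range $\eta^3\geq\rho_*$ contributes $O(1)$, by Lemma \ref{lem:exterior}. On the remaining range, $\int W^{-1}d\eta=\nu(Y_*+O(\tau^{1/4}))$ and $\int\eta W^{-1}d\eta=O(\nu A)$. This proves the last relation in \eqref{law}.
\end{proof}

\end{document}
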